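\documentclass[a4paper,11pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\BQ}{\mathbb{Q}}\newcommand{\BZ}{\mathbb{Z}}\newcommand{\BR}{\mathbb{R}}
\newcommand{\BF}{\mathbb{F}}\newcommand{\BP}{\mathbb{P}}\newcommand{\BT}{\mathbb{T}}
\newcommand{\CO}{\mathcal{O}}\newcommand{\CL}{\mathcal{L}}\newcommand{\CS}{\mathcal{S}}
\newcommand{\CB}{\mathcal{B}}\newcommand{\CD}{\mathcal{D}}\newcommand{\CE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}\newcommand{\fq}{\mathfrak{q}}\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}\,}\newcommand{\Nm}{\mathrm{Nm}}\newcommand{\Gr}{\mathrm{Gr}}
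\newcommand{\tr}{\mathrm{tr}\,}

\begin{document}
\title{A $3$-Converse Theorem over Totally Real Fields and the Hasse Principle for General Cubic Forms in Eight Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Hasse principle for rational cubic forms in eight variables which lie outside a fixed hypersurface in the space of coefficients and satisfy an explicit open condition at $3$. No conjecture is assumed. The rational zeros come from Heegner points. The main ingredient is a rank one converse to the Gross--Zagier--Kolyvagin theorem for a class of curves $y^2=x^3+k$ over totally real fields, at the prime $3$, which ramifies in the CM field. We prove it without Iwasawa theory, by applying Smith theory to the action of a cube root of unity on quaternionic modular forms.
\end{abstract}

\section{Introduction}
\subsection{Background}
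A rank one converse to the theorem of Gross--Zagier and Kolyvagin turns a descent computation into a rational point. Fan and Wan \cite{FW} established such a converse for CM elliptic curves over $\BQ$ at every prime. Its case $p=3$ solves Sylvester's equation $x^3+y^3=\ell$ for the primes $\ell\equiv4,7,8\pmod 9$. Over $\BQ$ the subject has since advanced quickly. Sylvester's conjecture has a direct proof by Yin and Burungale--Tian (see \cite{BT2}), and a converse for all elliptic curves over $\BQ$ and all primes has been announced in \cite{OA} (see also \cite{BT3}).

Behind Sylvester's problem stands the question of which cubic forms have a rational zero. Nonsingular cubic forms in $n\geq5$ variables are expected to satisfy the Hasse principle. This was proved for $n\geq10$ by Heath-Brown \cite{HB} and for $n=9$ by Hooley \cite{Ho1} in 1988. Singular forms in ten variables were recently settled by Bonolis--Browning--Glas--Wang \cite{BBGW}. For $n=8$, Hooley's theorem \cite{Ho2} assumes the Riemann hypothesis for a family of Hasse--Weil $L$-functions. Browning--Le Boudec--Sawin \cite{BLS} treat a set of forms of density one for each $n\geq 5$, but their method does not identify its members.

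Swinnerton-Dyer \cite{SD} studied diagonal forms through elliptic curves with $j=0$, assuming the finiteness of Shafarevich--Tate groups. We shall see that a general form in eight variables is also governed by curves with $j=0$, but these are defined over totally real fields of large degree. The proof in \cite{FW} rests on elliptic units and does not extend to such fields.

\subsection{Main Results}
This paper has two aims:
\begin{enumerate}[(A)]
\item to prove a converse theorem at the ramified prime $3$ over totally real fields;
\item to deduce from it an unconditional Hasse principle in eight variables.
\end{enumerate}
Let $C$ be a cubic form on $\BQ^8$, let $X\subset\BP^7$ be its zero locus, and let $\langle x,y,z\rangle$ be the symmetric trilinear form with $\langle x,x,x\rangle=C(x)$. We regard a line $L\subset\BP^7$ also as a two-dimensional vector space, and put
\[L^\perp=\{z:\langle x,y,z\rangle=0\text{ for all }x,y\in L\},\qquad q_x(z)=\langle x,z,z\rangle .\]
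Suppose $L\subset X$ and $\dim L^\perp=5$. The forms $q_x$, $x\in L$, descend to $L^\perp/L$, and their determinant is a binary cubic form $\delta_L(x)$. We call such a line \emph{split} over a field if it is defined over that field and $\delta_L$ has three distinct roots there.

\begin{theorem}\label{main}
There is a nonzero polynomial $\Delta$ in the coefficients of a cubic form in eight variables with the following property. Let $C$ be such a form over $\BQ$. Suppose that $\Delta(C)\neq0$ and that $X$ contains a line split over $\BQ_3$. If $X(\BQ_p)\neq\emptyset$ for all primes $p$, then $X(\BQ)\neq\emptyset$.
\end{theorem}

The condition $\Delta(C)\ne0$ serves only to ensure smoothness and the three dimension bounds of Lemma \ref{generic}. The condition at $3$ is open. By Hensel's lemma it holds, for example, whenever
\[C\equiv x_1^2x_3+x_1x_2x_4+x_2^2x_5+x_1x_6^2+x_2x_7^2+(x_1+x_2)x_8^2+C'(x_3,\dots,x_8)\pmod 3\]
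in some basis of $\BZ_3^8$. We have not been able to remove these two conditions, so the theorem does not cover every nonsingular form in eight variables.

Now let $F$ be totally real, let $K=F(\sqrt{-3})$, and let $E_k$ be the curve $y^2=x^3+k$. Over $K$ it has the endomorphism $\lambda=\sqrt{-3}$. For a finite place $v$ of $F$, we call $k\in F_v^\times$ \emph{suitable} if the following hold.
\begin{itemize}
\item If $v\mid3$, then $F_v=\BQ_3$ and $k\in-108\,F_v^{\times6}$. Thus $E_k$ is the curve $x^3+y^3=4z^3$.
\item If $v\nmid 3$ and both $-3$ and $k$ are squares in $F_v$, then $E_k$ has good reduction.
\end{itemize}

\begin{theorem}\label{converse}
Let $F$ be totally real of even degree. Let $k\in F^\times$ be totally negative, not a square in $K$, and suitable at every finite place. If the Selmer group $\Sel_\lambda(E_k/K)$ has dimension one over $\BF_3$, then $L(E_k/F,s)$ has a simple zero at $s=1$ and $E_k(F)$ has rank one.
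\end{theorem}

The two theorems are linked by a result on cubic surfaces. Write $D_f$ for the discriminant of a binary cubic form $f$.

\begin{theorem}\label{surface}
Let $F$ be totally real of even degree. Let $f,g$ be binary cubic forms over $F$ such that $D_f$ is totally negative, $D_g\neq0$ and $\sqrt{D_f}\notin K(\sqrt{D_g})$. Suppose that for each finite place $v$ the form $g$ takes a value $d_v\in F_v^\times$ on $F_v^2$ such that the curve $f(x,y)=d_vz^3$ has an $F_v$-point and $16D_fd_v^2$ is suitable. Then the surface $f(x,y)=g(u,w)$ has an $F$-point.
\end{theorem}

\subsection{Strategy and New Ideas}
\subsubsection{Strategy}
For a general line $L$, the equations $q_x=0$, $x\in L$, define a quartic del Pezzo surface $Z_L\subset\BP(L^\perp)$. If $L'$ is one of its sixteen lines, then
\begin{equation}\label{orth}
C(x+z)=C(x)+C(z)\qquad(x\in L,\ z\in L'),
\end{equation}
as in Brauer's method of diagonalization \cite{Br}. So $X$ contains a surface of the shape in Theorem \ref{surface}, over the field of definition of $L'$. By degenerating $L$ and using an Euler class, we make this field totally real. It lies in a tower of extensions of degrees $2$, $4$ and $5$, and points descend along such a tower. That step uses the recent theorem of Alexeev--Schreieder \cite{AS} on cubic surfaces.

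\subsubsection{Smith theory}
As in \cite{BT1} and \cite{FW}, we make $L(E_k,s)$ a factor of the $L$-function of a Rankin pair whose modular form has CM by $K$. As in \cite{BD} and \cite{Zh}, we detect the Heegner point by its reduction at an inert prime, which is a toric period on a definite quaternion algebra. Usually a main conjecture shows that this period does not vanish. Here the torus contains an element of order three, so restriction to the torus is Hecke equivariant modulo $3$. This is the Brauer homomorphism of Treumann--Venkatesh \cite{TV}. It gives at once \emph{some} form with nonzero period. The Selmer hypothesis forces that form to be CM modulo a large power of $3$, by an argument of the type used by Hida--Tilouine \cite{HT}.

The remaining difficulty is that many CM forms, with different CM types, are congruent to ours. The projector to the right one has a large denominator, which a congruence modulo $3$ cannot absorb. We choose the level so that this projector is nevertheless integral (Lemma \ref{integral}). This is the source of the condition at $3$.

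\subsubsection{One elliptic curve instead of two}
The method of \cite{SD} would apply the converse theorem to both curves $f=dz^3$ and $g=dz^3$. This is not possible here, because we cannot control the square factors of $D_g$. We apply it to the first curve only, and take $d$ to be a value of $g$ whose new prime factors do not affect the Selmer group. Such values come from a weak analogue over $F$ of the theorem of Heath-Brown and Moroz \cite{HBM} (Proposition \ref{values}).

\subsection{Notations and conventions}
\noindent{\bf Fields.} We write $\omega$ for a primitive cube root of unity, $c$ for the nontrivial automorphism of $K/F$, and $\chi_a$ for the character of $F(\sqrt a)/F$. A hat denotes finite adeles.

\medskip\noindent{\bf Characters.} Class field theory sends uniformizers to arithmetic Frobenius elements, and we use it to identify characters. The $3$-adic cyclotomic character is $\epsilon$.

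\medskip\noindent{\bf Coefficients.} $\CO$ is the ring of integers of a sufficiently large finite extension of $\BQ_3(\omega)$, with uniformizer $\varpi$ and residue field $\BF$. A bar denotes reduction. We fix an isomorphism $\overline{\BQ}_3\cong\mathbb C$.

\section{Selmer groups}
In this section $F$ is totally real, $k\in F^\times$ is not a square in $K$, and $E=E_k$. The group $G_F$ acts on $E[\lambda]=\{O,(0,\pm\sqrt k)\}$ by $\chi_k$. Put $\eta=\chi_k|_{G_K}$. With coefficients in $\BF_3$, the eigenspace decomposition under $c$ is
\[H^1(K,\eta)=H^1(F,\chi_k)\oplus H^1(F,\chi_{-3k}).\]
For a finite place $v$ of $F$ let $H_v=\bigoplus_{w\mid v}H^1(K_w,\eta)$, and let $\CL_v(k)\subset H_v$ be the image of the Kummer map for $\lambda$. It is stable under $c$ and is its own annihilator for the Tate pairing. It is the unramified subspace if $v\nmid3$ is a place of good reduction.

We call $v\nmid3$ \emph{silent} if $\eta$ is nontrivial on the decomposition groups above $v$. Then $H_v=0$, by local duality and the Euler characteristic formula.

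\begin{lemma}\label{local}
\begin{enumerate}[(i)]
\item Let $v$ be inert in $K$ and not silent. The two eigenlines of $c$ in $H_v=\mathrm{Hom}(G_{K_v},\BF_3)$ are the unramified line and the line $H_v^{\rm tr}$ of characters which kill the square of a Frobenius lift in $G_{F_v}$. If $E$ has bad reduction at $v$, then $\CL_v(k)=H_v^{\rm tr}$.
\item If $v\mid3$ and $k$ is suitable, $\CL_v(k)$ consists of the characters of conductor dividing $\lambda^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) A Frobenius lift commutes with its square and acts by $-1$ on tame inertia modulo $3$. This gives the first assertion. In the case of bad reduction, inertia acts nontrivially on $T_3E$ through $\mu_3$. So $K_v(E[3])/K_v$ is ramified, and so is the Kummer class of $(0,\sqrt k)$.

(ii) Over $K_v$ we have $E\cong E_4$, and the Kummer map is $(x,y)\mapsto y-2\in K_v^\times/K_v^{\times3}$. Since $(y-2)(y+2)=x^3$, its image consists of unit classes. Being its own annihilator, it therefore contains the unramified character. The point $(0,-2)$ gives the character of $K_v(\sqrt[3]2)$, which has conductor $\lambda^2$. Both spaces in the statement have dimension two, so they are equal.
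\end{proof}

By a \emph{Selmer structure} we mean a family of $c$-stable subspaces $\CL_v\subset H_v$, each equal to its own annihilator and almost all unramified.

\begin{lemma}\label{cut}
Let $\fq$ be inert in $K$ and not silent, with $\CL_\fq$ unramified. Suppose that some Selmer class has nonzero localization at $\fq$. If $\CL_\fq$ is replaced by $H_\fq^{\rm tr}$, the Selmer group is replaced by the kernel of its localization at $\fq$.
\end{lemma}
\begin{proof}
By Poitou--Tate duality the Selmer group relaxed at $\fq$ has one-dimensional image in $H_\fq$. By hypothesis this image is the unramified line.
\end{proof}

Let $R$ be the set of places of bad reduction which are inert in $K$ and not silent.

\begin{lemma}\label{parity}
Under the hypotheses of Theorem \ref{converse}, $\#R$ is odd and $E/F$ has root number $-1$.
\end{lemma}
\begin{proof}
Let $\pm$ denote the eigenspaces of $c$. The Greenberg--Wiles formula gives
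\[\dim\Sel_\lambda^+-\dim\Sel_\lambda^-=\sum_v\bigl(\dim\CL_v(k)^+-\dim H^0(F_v,\chi_k)\bigr).\]
The real places contribute $0$ as $k<0$. The places above $3$ are even in number and contribute equally. A place in $R$ contributes $\pm1$ by Lemma \ref{local}(i). Every other place is silent or good, and contributes $0$. So $\#R$ is odd.

Since $E(K)[\lambda]=0$, the $\lambda$-torsion of $\Sel_{3^\infty}(E/K)$ has order $3$. If this Selmer group were finite, it would be a nonzero cyclic $\BZ_3[\omega]$-module, and its two $c$-eigenspaces would be cyclic groups. This is incompatible with the Cassels pairing. Hence $\Sel_{3^\infty}(E/F)$ has corank one. The $3$-parity theorem for curves with a $3$-isogeny \cite{Ce} gives the root number.
\end{proof}

\section{Smith theory and the $3$-converse theorem}
In this section we prove Theorem \ref{converse}. Put $R^+=R\cup\{v\mid3\}$.

\subsection{The Rankin pair}
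Let $\psi:G_K\to\BZ_3[\omega]^\times$ be the character on $T_3E$. Let $\psi_1$ be that of the Fermat cubic. It is unramified outside $3$, and $\psi_1\equiv1\pmod3$ because the nine flexes are defined over $K$. As $E$ is a sextic twist of the Fermat cubic, $\psi=\psi_1\eta\chi$ with $\chi^3=1$ and $\chi^c=\chi^{-1}$.

By Tate's lifting theorem, applied to $\Gal(K(\sqrt k)/F)\subset\mathrm{PGL}_2(\mathbb C)$, there is a character $\mu_0$ of $G_K$ of $2$-power order with $\mu_0^c/\mu_0=\eta$. Put
\[\mu=\mu_0\chi^{-1},\qquad\xi=\psi/\mu,\qquad\bar\rho=\Ind\bar\xi .\]
Then $\bar\xi^c=\bar\mu^{-1}$ and $\bar\xi/\bar\xi^c=\eta$, so $\bar\rho$ is absolutely irreducible.

At a place $v$ which is not silent, $\eta$ is trivial, so $\mu_0=\nu_v\circ\Nm$ for a character $\nu_v$ of $F_v^\times$. Among these places, $\chi$ is ramified exactly at those of $R^+$. At $v\mid3$ the character $\chi$ has conductor $\lambda^2$, and $\xi\mu_0=\psi_1\chi^2$ is the character of the curve $x^3+y^3=2z^3$. This curve has conductor $36$, and its inertial type at $3$ is tame of order $4$.

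For $v\in R^+$ choose a root of unity $t_v\in K_v$ of $3$-power order such that $\zeta_v:=\mu(t_v)$ is a primitive cube root of unity. Choose $\sigma_v$ in the inertia group of $K_v$ corresponding to $t_v$. Then
\begin{equation}\label{sigma}
t_v^c=t_v^{-1},\qquad\epsilon(\sigma_v)=\nu_v(\sigma_v)=1,\qquad\xi(\sigma_v)=\zeta_v .
\end{equation}
For the last equality, note that $\psi_1(\sigma_v)$ is a root of unity congruent to $1$ modulo $3$.

\subsection{Level structures}
By Lemma \ref{parity} there is a quaternion algebra $B/F$ ramified exactly at $R$ and at all real places but one. Embed $K$ in $B$ and choose a maximal order $\CO_B\supset\CO_K$. Let $\Sigma$ be a finite set of finite places containing $R^+$, all places where $\psi$ or $\mu$ ramifies, and at least one silent place. We define a group $U=\prod U_v$ and a character $\kappa=\prod\kappa_v$ of $U$.
\begin{itemize}
\item For $v\notin\Sigma$, let $U_v=\CO_{B,v}^\times$ and $\kappa_v=1$.
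\item For $v\in\Sigma$ silent, let $U_v$ be a deep principal congruence subgroup and $\kappa_v=1$.
\item For $v\in\Sigma$ not silent, let $U_v=\CO_{B,v}^\times$ if $v\nmid3$, and let $U_v\subset\GL_2(\BZ_3)$ be the inverse image of $\mathrm{SL}_2(\BF_3)$ if $v\mid3$. Let $\kappa_v=\kappa_v'\cdot(\nu_v^{-1}\circ\mathrm{Nrd})$, where $\kappa'_v$ has order dividing $3$ and agrees with $\chi$ on $\CO_{K,v}^\times$. It is trivial if $v\notin R^+$, it factors through the residue field if $v\in R$, and it factors through $\mathrm{SL}_2(\BF_3)$ if $v\mid3$.
\end{itemize}
We take the silent levels so deep that $\kappa=\mu^{-1}$ on $U\cap\hat K^\times$, and that $U$ contains no nontrivial root of unity of degree at most $2$ over $F$. Note that $\omega$ normalizes $U$ and $\kappa$.

For a cuspidal representation $\pi$ of parallel weight two, let $\rho_\pi$ be the representation in which Frobenius at a good place $v$ has trace $T_v$ and determinant $\mathrm N(v)S_v$. All our $\pi$ are discrete series at $R\ne\emptyset$, so local-global compatibility holds by \cite{Ca2} and \cite{Sa}.

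\begin{lemma}\label{types}
Let $v\in\Sigma$ be not silent, and suppose that $\pi_v$ contains $\kappa_v$. Put $\rho_v=\rho_\pi|_{G_{F_v}}\otimes\nu_v$.
\begin{enumerate}[(i)]
\item If $v\notin R^+$, then $\rho_v$ is unramified.
\item If $v\in R$, then $\rho_v$ is induced from $K_v$, and inertia acts by $\chi\oplus\chi^{-1}$.
\item If $v\mid3$, then $\rho_v|_{G_{K_v}}$ becomes crystalline after a ramified quadratic twist.
\item If $v\in R^+$, $\rho_\pi=\Ind\xi'$ and $\xi'(\sigma_v)\neq\zeta_v^{-1}$, then $\xi'=\xi$ on the inertia group of $K_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (ii) are standard. The only irreducible representation of $\GL_2(\BF_3)$ containing a cubic character of $\mathrm{SL}_2(\BF_3)$ is the cuspidal one attached to a character of $\BF_9^\times$ of order $4$. So at $v\mid 3$ the inertial type is tame of order $4$, which gives (iii). In (iv), $\xi'$ agrees on inertia with $\xi$ or $\xi^c$. For $v\in R$ this is (ii). For $v\mid3$ it follows from (iii), the two cases being the two possible Hodge--Tate types. Now use \eqref{sigma}.
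\end{proof}

\subsection{Rigidity of the CM locus}
Let $\fm$ be the maximal ideal attached to $\bar\rho$ in the algebra of good Hecke operators. Each Hecke algebra $\BT$ below is localized at $\fm$ and reduced, and carries a lift $\rho:G_F\to\GL_2(\BT)$ of $\bar\rho$ \cite{Ca3}. Fix $\tau\in G_K$ with $\eta(\tau)=-1$. Choose a basis in which $\rho(\tau)$ is diagonal and $\rho_{11}$ lifts $\bar\xi$ on $G_K$. Put
\[\Xi(g)=\rho_{11}(g)=\frac{\tr\rho(\tau g)-\rho_{22}(\tau)\tr\rho(g)}{\rho_{11}(\tau)-\rho_{22}(\tau)},\qquad I=\bigl(\tr\rho(g):g\notin G_K\bigr).\]
By Chebotarev's theorem, the operators $\tr\rho(g)$ and $\Xi(g)$ commute with all Hecke equivariant maps.

Modulo $I$ the matrices $\rho(g)$, $g\notin G_K$, are antidiagonal, so $\rho(G_K)$ is diagonal. Conversely, if $\rho(G_K)$ is diagonal in a quotient of $\BT$, then $I$ vanishes there. Indeed $\rho(g)$ then interchanges the eigenlines of $\rho(\tau)$. We shall twice use the following remark. If $g\notin G_K$, $\sigma\in G_K$, $n=\rho(\sigma)-1$, and $\rho(g)n=an$ for a scalar $a$ in a ring containing $\BT$, then
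\begin{equation}\label{trick}
a\,n_{11}=\rho_{11}(g)n_{11}+\rho_{12}(g)n_{21}\in I .
\end{equation}

Fix $m\geq1$. A generator $s$ of $\Sel_\lambda(E/K)$ lies in $H^1(F,\chi_s)$, where $\chi_s$ is $\chi_k$ or $\chi_{-3k}$. As $\chi_s\neq1,\chi_{-3}$, there is $g\in G_F$ with $\chi_s(g)=1$ and $\epsilon(g)\equiv-1\pmod{3^m}$. The class $s$ remains nonzero over the abelian extension $F(\mu_{3^m},\sqrt k)$, so we may also arrange $s(g)\neq0$. Hence there is a prime $\fq\notin\Sigma$ with
\[\mathrm N\fq\equiv-1\pmod{3^m},\qquad\mathrm{loc}_\fq(s)\neq0 .\]

Let $B'\supset K$ be the totally definite algebra with finite ramification $R\cup\{\fq\}$. Identify $\hat B'$ with $\hat B$ away from $\fq$, compatibly with $\hat K$, and use the maximal level at $\fq$. Let $M$ be the localization at $\fm$ of
\[\{\varphi:B'^\times\backslash\hat B'^\times\to\CO\ :\ \varphi(gu)=\kappa(u)\varphi(g)\text{ for }u\in U\},\]
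and from now on let $\BT$ be its Hecke algebra. Every $b\in B'^\times\cap gUg^{-1}$ is central, since $b^2/\mathrm{Nrd}(b)$ is a root of unity and so equals $1$. We refer to this property as neatness.

\begin{proposition}\label{rigid}
We have $I\subset3^m\BT$.
\end{proposition}
\begin{proof}
Otherwise $\BT/3^m$ has a quotient in which $I$ has length one. In this quotient the off-diagonal entries of $\rho|_{G_K}$ give two cocycles with values in $\BF(\eta)$. At least one of them, say $b$, is nonzero. It vanishes at $\tau$, so it is not a coboundary. By Lemma \ref{cut} the Selmer group with the condition $H_\fq^{\rm tr}$ at $\fq$ is zero. We obtain a contradiction by checking that $b$ satisfies all its local conditions.

There is no condition at a silent place. At the other places outside $R^+\cup\{\fq\}$, inertia acts by scalars, so $b$ is unramified.

Let $v\in R\cup\{\fq\}$ and let $g\in G_{F_v}$ be a Frobenius lift. Then $\tr\rho(g)\in 3^m\BT$. For $v\in R$ the trace is zero by Lemma \ref{types}(ii). For $v=\fq$ the local representations are special, so $\tr\rho(g)$ is $\mathrm N\fq+1$ times an operator $\Pi$, the action of a uniformizer of $B'_\fq$. To make this a relation in $\BT$, we enlarge $\CO$ if necessary, replace $M$ by one of the two summands on which $\Pi$ has a fixed residual eigenvalue, and treat each summand in turn. On it $\Pi$ is a square root of $S_\fq$, and so lies in the Hecke algebra. The proposition and its consequence $IM\subset3^mM$ are to be read on each summand in this way. By Cayley--Hamilton, $\rho(g^2)$ is scalar modulo $3^m$. So $b\in H_v^{\rm tr}\otimes\BF$.

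Let $v\mid3$, and compose $b$ with a linear map $\BF\to\BF_3$. Over $K_v^{\rm ur}$, the extension defined by $b$ is a subquotient of $\rho\otimes\nu_v$. By Lemma \ref{types}(iii) and \cite{Ki}, its twist by the ramified quadratic character comes from an extension $0\to G\to G'\to G''\to0$ of finite flat group schemes. The groups $G$ and $G''$ are Oort--Tate groups $x^3=ax$ with $0\le v_\lambda(a)\leq2$. Their generic fibres are ramified, so $v_\lambda(a)=1$.

Let $K'$ be the quadratic extension of $K_v^{\rm ur}$. The fibre of $G'$ over a nonzero point of $G''(\CO_{K'})$ is a $G$-torsor. Its discriminant is that of $G$, which has valuation $6$ in $K'$. Its generic fibre is the cubic algebra defined by $b$. So $b$ has conductor exponent at most $3$ over $K'$, and hence at most $2$ over $K_v$. Lemma \ref{local}(ii) finishes the proof.
\end{proof}

\begin{lemma}\label{integral}
For $v\in R^+$, the operator $e_v=(\Xi(\sigma_v)-\zeta_v^{-1})/(\zeta_v-\zeta_v^{-1})$ preserves $M$.
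\end{lemma}
\begin{proof}
Define $M'$ in the same way as $M$, but with $\kappa_v'$ replaced by $1$. Since $\kappa_v'\equiv1\pmod\lambda$ and $\kappa'_v$ is trivial on the centre, neatness gives $M/\lambda=M'/\lambda$. By Proposition \ref{rigid}, $I$ kills this module.

Put $n=\rho(\sigma_v)-1$, and consider the eigenforms in $M'$ after twisting by $\nu_v$. If $v\in R$, they are special at $v$. Then $\rho(g)n=an$ for a Frobenius lift $g$, where $a$ is a unit multiple of the action of a uniformizer of $B_v$.

If $v\mid3$, each eigenform or its twist by $\chi_{-3}$ is unramified at $v$, according to the sign of the involution $\mathrm{diag}(-1,1)$. As $F_v=\BQ_3$ and $\bar\rho|_{G_{F_v}}$ is reducible, this unramified form is ordinary. Take $g\notin G_K$ in the inertia group. By \eqref{sigma} we again have $\rho(g)n=an$, where $a$ is a unit multiple of the involution.

In both cases $a$ is an automorphism of $M'$ commuting with the Hecke operators. By \eqref{trick}, $n_{11}M'\subset IM'\subset\lambda M'$. Hence $(\Xi(\sigma_v)-1)M\subset\lambda M$.
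\end{proof}

\subsection{The toric period}
Let $\Gamma=\hat K^\times/K^\times(U\cap\hat K^\times)$ and $\Gamma_0=\Gamma/\hat F^\times$. For each $\gamma\in\Gamma_0$ fix a representative in $\hat K^\times$ and a lift of it to $G_K$, both denoted by $\gamma$. These choices do not depend on $m$. For $\varphi\in M$ put
\[\Lambda(\varphi)=\sum_{\gamma\in\Gamma_0}\psi(\gamma)\,\bigl(\Xi(\gamma)^{-1}\varphi\bigr)(\gamma).\]

\begin{proposition}\label{period}
There is $\varphi\in M$ such that $\Lambda\bigl(\prod_{v\in R^+}e_v\,\varphi\bigr)$ is a unit.
\end{proposition}
\begin{proof}
Let $\varphi$ be invariant under right translation by $\omega$. For $t\in\hat K^\times$, $v\notin\Sigma\cup\{\fq\}$ and $g\in B_v^\times$ we have $\varphi(tg)=\varphi(\omega tg\omega^{-1})=\varphi(t\omega_vg)$. So in the sum defining $T_v\varphi(t)$, only the cosets fixed by $\omega$ survive modulo $3$. This gives
\[T_v\varphi(t)\equiv\begin{cases}\varphi(t\varpi_w)+\varphi(t\varpi_{w^c})&\text{if }v=ww^c\text{ in }K,\\0&\text{if $v$ is inert}\end{cases}\pmod3,\]
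where $\varpi_w$ is a uniformizer at $w$.

Let $r(\varphi)$ be the restriction of $\varphi$ to $\hat K^\times$, reduced modulo $3$. It lies in the module $\mu^{-1}\cdot\mathrm{Map}(\Gamma,\CO/3)$. Let $\theta$ be the action of $\hat K^\times$ on this module by translation. We have shown that $r$ is Hecke equivariant when the Hecke operators act on the target through $\Ind\theta$. The $\fm$-part of the target is $\CS\oplus\CS'$, where $\theta$ is residually $\bar\mu^{-1}=\bar\xi^c$ on $\CS$ and residually $\bar\xi$ on $\CS'$. Thus $\Xi$ acts by $\theta^c$ on $\CS$ and by $\theta$ on $\CS'$. For $\varphi\in M$ invariant under $\omega$ we obtain
\begin{equation}\label{smith}
\Lambda(\varphi)\equiv\sum_{\gamma\in\Gamma_0}\eta(\gamma)\,r_\CS(\varphi)(\gamma/\gamma^c)+r_{\CS'}(\varphi)(1)\sum_{\gamma\in\Gamma_0}\eta(\gamma)\pmod\varpi .
\end{equation}
The last sum is zero.

On $\CS$ the operator $\Xi(\sigma_v)$ is $\theta(t_v^{-1})=\zeta_v$. So $r_\CS\bigl((\Xi(\sigma_v)-\zeta_v)\varphi\bigr)$ vanishes modulo $3$. By Lemma \ref{integral} we may divide by $\zeta_v-\zeta_v^{-1}$, and we get $r_\CS(e_v\varphi)\equiv r_\CS(\varphi)\pmod\lambda$. The form $e_v\varphi$ is again invariant under $\omega$. By induction,
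\[\Lambda\Bigl(\prod_{v\in R^+}e_v\,\varphi\Bigr)\equiv\Lambda(\varphi)\pmod\varpi .\]

Let $\Gamma'$ be the prime-to-$3$ part of $\Gamma$, and let $h=\mu^{-1}\mathbf 1_{\Gamma'}$, which reduces into $\CS$. Define $\varphi_0(btu)=h(t)\kappa(u)$ on $B'^\times\hat K^\times U$, and $\varphi_0=0$ elsewhere. This is well defined. Indeed, if $t'=btu$, then the commutator of $b$ and $\omega$ has norm one and lies in a conjugate of $U$. It is therefore trivial, so $b\in K^\times$.

The function $\varphi_0$ is invariant under $\omega$, and its $\fm$-component $\varphi$ has $r_\CS(\varphi)=h$. Since $\bar\mu^{-1}(\gamma/\gamma^c)=\eta(\gamma)$, the right side of \eqref{smith} is the order of the group $\{\gamma\in\Gamma_0:\gamma/\gamma^c\in\Gamma'\}$. In $\Gamma_0$ we have $\gamma/\gamma^c=\gamma^2$, so this order is prime to $3$.
\end{proof}

\subsection{Reduction of Heegner points}
Let $Y/F$ be the Shimura curve for $B$ of level $\ker\kappa$. Let $x_g$, $g\in\hat B^\times$, be its CM points attached to $K\subset B$. We recall the following facts from \cite{Ca1}, \cite{Ja} and \cite{CV}.
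\begin{itemize}
\item $Y$ has good reduction $\bar Y$ at $\fq$. Its geometric supersingular points form the class set $\mathcal Y$ of $B'$ of level $\ker\kappa$.
\item For $t\in\hat K^\times$ and $g$ with trivial component at $\fq$, the point $x_{tg}$ reduces to the class of $tg$.
\item The curve $Y_0(\fq)$ has a regular model whose special fibre consists of two copies of $\bar Y$. They cross transversally at $\mathcal Y$, glued by Frobenius.
\end{itemize}
The next statement is a form of Mazur's principle; compare \cite{Ri}.

\begin{proposition}\label{principal}
If $\varphi\in M$ and $D$ is a principal divisor on $\bar Y$ supported on $\mathcal Y$, then $\varphi(D)\equiv0\pmod{3^m}$.
\end{proposition}
\begin{proof}
Let $J_0$ be the Jacobian of $Y_0(\fq)$, let $J^{\rm old}$ be its $\fq$-old subvariety, and let $A=J_0/J^{\rm old}$. The identity component of the reduction of $J_0$ is an extension of $\mathrm{Jac}(\bar Y)^2$ by a torus $\mathcal T$. The characters of $\mathcal T$ are the divisors on $\mathcal Y$ of degree zero on each component of $\bar Y$. After a choice of root of unity, $\varphi$ defines an element of $\mathcal T[3^m]\otimes\CO$.

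The divisor $D$ is principal on both copies of $\bar Y$. So the character $D$ extends to the whole identity component, and the extension kills the image of the abelian variety $J^{\rm old}$. It therefore suffices to show that $\varphi$ maps to zero in $A[3^m]\otimes\CO$.

Put $e_\kappa=\sum_{u\in U/\ker\kappa}\kappa(u)^{-1}u$. By neatness $\varphi$ lies in the image of $e_\kappa$. The monodromy pairing is induced by the standard pairing on $\BZ[\mathcal Y]$, so it is perfect at the non-Eisenstein ideal $\fm$. Hence $\varphi=(\sigma-1)e_\kappa Q$ with $Q\in(J_0[3^m]\otimes\CO)_\fm$, where $\sigma$ generates tame inertia at $\fq$.

By the Jacquet--Langlands correspondence, the lattice $W=e_\kappa(T_3A\otimes\CO)_\fm$ involves the same eigenforms as $M$, and it splits in the same way under $\Pi$. So $IW\subset3^mW$. Up to a twist unramified at $\fq$, the group $G_F$ acts on $W$ through $\rho$ and $M_2(\BT)$. The matrix $n=\rho(\sigma)-1$ has trace zero and off-diagonal entries in $I$. Formula \eqref{trick} applies with $g$ a Frobenius lift and $a$ a unit multiple of $\Pi$, which is an automorphism of $W$ commuting with $G_F$. Thus $nW\subset IW\subset3^mW$, as required.
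\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
Let $H$ be a number field over which the points $x_{\gamma u}$, $\gamma\in\Gamma_0$, $u\in U$, are defined. Let $\CD$ be the Hecke submodule of $(\mathrm{Pic}(Y_H)\otimes\CO)_\fm$ which they generate. It is a finitely generated $\CO$-module. Put
\[P=\prod_{v\in R^+}\bigl(\Xi(\sigma_v)-\zeta_v^{-1}\bigr)\sum_{\gamma\in\Gamma_0}\psi(\gamma)\,\Xi(\gamma)^{-1}\sum_{u\in U/\ker\kappa}\kappa(u)^{-1}x_{\gamma u}\in\CD .\]
Neither $\CD$ nor $P$ depends on $m$. By Propositions \ref{principal} and \ref{rigid}, reduction at $\fq$ gives a pairing $\CD/I\CD\times M\to\CO/3^m$ compatible with the Hecke operators. By Proposition \ref{period}, $P$ pairs with some $\varphi$ to a unit multiple of $[U:\ker\kappa]\,\lambda^{\#R^+}$. As $m$ is arbitrary, $P$ is not torsion in $\CD/I\CD$.

The Hecke action on $\CD[1/3]$ is semisimple. So $P$ has a nonzero component at some $\pi$ which contains $\kappa$ and is killed by $I$. Then $\rho_\pi=\Ind\xi'$, where $\xi'$ is the specialization of $\Xi$, and $\xi'(\sigma_v)\neq\zeta_v^{-1}$ for all $v\in R^+$.

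By Lemma \ref{types}, $\xi'/\xi$ can ramify only at the silent places of $\Sigma$. It has pro-$3$ image, so it is tame there. Hence $\mu'=\psi/\xi'$ has finite order and equals $\kappa^{-1}$ on $U\cap\hat K^\times$. Since $\det\Ind\psi=\epsilon$, its restriction to $\hat F^\times$ is the inverse of the central character of $\pi$. So the $\pi$-component of $P$ is a nonzero Heegner point for the pair $(\pi,\mu')$. By the Gross--Zagier formula \cite[Theorem 1.2]{YZZ}, the Rankin $L$-function
\[L(\xi'\mu',s)\,L(\xi'^c\mu',s)=L(E/F,s)\,L(\xi'^c\mu',s)\]
has a simple zero at $s=1$. The first factor vanishes there by Lemma \ref{parity}, so its zero is simple.

Finally, $E$ is automorphic and is supercuspidal at the places of $R\neq\emptyset$. For such a curve, analytic rank one implies rank one. This is the Gross--Zagier--Kolyvagin theorem over $F$, which follows from \cite{YZZ} and \cite{Ne} applied over an auxiliary CM extension supplied by \cite{FH}.
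\end{proof}

\section{Rational points on cubic surfaces}
In this section we deduce Theorem \ref{surface} from Theorem \ref{converse}.

\subsection{Values of binary cubic forms}
\begin{proposition}\label{values}
Let $F$ be totally real and let $g$ be an irreducible binary cubic form over $F$. Let $F'/F$ be abelian of degree prime to $3$, and let $\sigma\in\Gal(F'/F)$. Let $S$ be any sufficiently large finite set of finite places. For $v\in S$ let $d_v\neq0$ be a value of $g$ on $F_v^2$. Then $g$ takes a value $d\ne 0$ on $F^2$ such that
\begin{itemize}
\item $d\in d_vF_v^{\times3}$ for $v\in S$;
\item every $v\notin S$ with $v(d)\neq0$ has Frobenius element $\sigma$ in $F'/F$.
\end{itemize}
\end{proposition}
\begin{proof}
Put $n=[F:\BQ]$. Write $g(u,w)=a\,\Nm(u-\vartheta w)$, where $\vartheta$ generates a cubic extension $N/F$. Let $l:N\to F$ be a linear form with kernel $F+F\vartheta$, and let $\|\cdot\|$ be the maximum of the archimedean absolute values on $N$. We look for $u-\vartheta w$ as a product $\alpha\beta$ of two prime elements with $l(\alpha\beta)=0$.

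By Minkowski's second theorem there is an integer $n_0$ with the following property. In every $\CO_F$-submodule of $\CO_N$ of rank two, vectors attaining the two successive minima over $F$ span a submodule of index dividing $n_0$. We require $S$ to contain:
\begin{itemize}
\item the places dividing $6n_0$, and those ramified in $N$ or $F'$;
\item the places where $a$ is not a unit, or where $l(xy)$ is not a perfect pairing on $\CO_N$;
\item enough places for their decomposition groups to generate $\Gal(F'/F)$.
\end{itemize}

Write $d_v=a\,\Nm(x_v)$ with $l(x_v)=0$. Choose $r_v,s_v\in F_v^\times$ such that $\alpha_0=(r_v)_{v\in S}$ and $\beta_0=(s_vx_v)_{v\in S}$ are integral, and both of their norms have Artin symbol $\sigma^{-1}$. This is possible because $3\nmid[F':F]$. Let $\mathsf m\in\CO_F$ be an $S$-unit which is highly divisible at each place of $S$, and put $\CB=\{\beta\in\CO_N:\beta\equiv\beta_0\bmod\mathsf m\}$.

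Call an element \emph{prime} if its divisor outside $S$ is one prime of degree one over $F$. By reciprocity, it suffices to find primes $\alpha\equiv\alpha_0\pmod{\mathsf m^2}$ and $\beta\in\CB$, with totally positive norms to $F$, such that $l(\alpha\beta)=0$.

\medskip\noindent\emph{Step 1: most progressions contain a prime.} Call $(\beta_1,\beta_2)\in\CB\times\mathsf m\CO_N$ \emph{admissible} if no prime outside $S$ divides both entries. Fix $e>0$. We claim that for all but $O(Y^{6n}(\log Y)^{-e})$ admissible pairs with $\|\beta_i\|\leq Y$, some $\beta_1+t\beta_2$ with $t\in\CO_F$ is prime and has totally positive norm.

Put $H=\lceil\log Y\rceil^{e+3}$, with $e$ an integer, and $z=H^{3n}$. On $\CB$, let $w_1(\beta)$ be the logarithm of the norm of the prime if $\beta$ is prime, and $0$ otherwise. Let $w_2$ be $c_z$ times the indicator function of those $\beta$ with no prime factor outside $S$ of norm at most $z$.

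Mitsui's prime number theorem (\cite{Mi}, in the form given in \cite{Ka}) counts prime elements in a convex region and a residue class whose modulus has size $(\log Y)^{O(1)}$. It saves any power of $\log Y$. The fundamental lemma of the sieve does the same for $w_2$. For the right constant $c_z\asymp\log z$ the main terms agree, and $w=w_1-w_2$ satisfies
\begin{equation}\label{SW}
\sum w(\beta)\ll_jY^{3n}(\log Y)^{-j}\qquad\text{for every }j.
\end{equation}
Here $\beta\in\CB$ runs over a class modulo $\mathsf mh$, with $h\in\CO_F$ and $0<\|h\|\leq H$, inside a convex subset of a ball of radius $Y(\log Y)^{O(1)}$ about $0$.

Let $\mathcal Q\subset F\otimes\BR$ be a cube of side $H$ within distance $(\log Y)^{O(1)}$ of $0$. Summing over all pairs in $\CB\times\mathsf m\CO_N$ with $\|\beta_i\|\le Y$, we have
\[\sum_{\beta_1,\beta_2}\Bigl|\sum_{t\in\mathcal Q\cap\CO_F}w(\beta_1+t\beta_2)\Bigr|^2\ll H^nY^{6n}(\log Y)^2 .\]
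Indeed, the right side bounds the diagonal terms. For $t\neq t'$, fix $\beta_1+t\beta_2$ and apply \eqref{SW} to $\beta_1+t'\beta_2$ with $h=t-t'$.

Let $H'=z^u$ with $u$ a large fixed integer, and consider the $2^n$ cubes given by $H'\leq\pm t\leq2H'$ at the real places. Each is a union of cubes $\mathcal Q$. So the average of $w(\beta_1+t\beta_2)$ over each of them has mean square $O(H^{-n}(\log Y)^2)$.

For an admissible pair, the primes above $\fp\notin S$ exclude at most three classes of $t$ modulo $\fp$. By the fundamental lemma the average of $w_2$ is then $\gg(\log z)^{-2}\gg(\log Y)^{-1/2}$. So, with the stated number of exceptions, each of the $2^n$ cubes contains a $t$ with $w_1(\beta_1+t\beta_2)>0$.

Discard also the pairs for which some archimedean absolute value of $\beta_2$ is less than $Y(\log Y)^{-e}$. For the remaining pairs, $\Nm(\beta_1+t\beta_2)$ has the signs of $t\,\Nm(\beta_2)$. So it is totally positive on one of the cubes. This proves the claim.

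\medskip\noindent\emph{Step 2: most primes $\alpha$ give an admissible pair.} By Mitsui's theorem there are $\gg A^{3n}/\log A$ totally positive primes $\alpha\equiv\alpha_0\pmod{\mathsf m^2}$ with $\|\alpha\|\leq A$.

For $\gamma\ne0$ in $\CO_N$ let $\gamma^\perp=\{\beta\in\CO_N:l(\gamma\beta)=0\}$. Its covolume is comparable to the height $\mathrm{Ht}(\gamma)\ll\|\gamma\|^n$ of the point $F\gamma\in\BP^2(F)$. If $\|\gamma\|\le A$, it has $O(A^{2n}/\mathrm{Ht}(\gamma))$ elements of size at most $A$. There are $O(T^3)$ points of $\BP^2(F)$ of height at most $T$. So only $O(A^{3n}(\log A)^{-2n})$ of our $\alpha$ are orthogonal to a nonzero $\gamma$ with $\|\gamma\|\leq\sqrt A/\log A$. For the others, the successive minima $\gamma_1,\gamma_2$ of $\alpha^\perp$ have size $O(\sqrt A\log A)$.

At the places of $S$, the element $\alpha_0\beta_0/\alpha$ is orthogonal to $\alpha$ and congruent to $\beta_0$ modulo $\mathsf m$. Hence $\alpha^\perp\cap\CB$ contains an element $\beta_1=(a_1\gamma_1+a_2\gamma_2)/n_0$ with $a_i\in\CO_F$. Only the class of $(a_1,a_2)$ modulo $n_0\mathsf m$ matters. For each class fix a representative which is coprime outside $S$, and fix $b_1,b_2\in\CO_F$ such that $a_1b_2-a_2b_1$ is an $S$-unit. Put $\beta_2=\mathsf m(b_1\gamma_1+b_2\gamma_2)$. Then $\beta_1,\beta_2$ form a basis of $\alpha^\perp$ outside $S$, of size at most $Y\asymp\sqrt A\log A$.

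This pair is admissible. Otherwise $\alpha^\perp\subset\fP$ for some $\fP$ above $\fp\notin S$. Then the plane $\alpha^\perp\bmod\fp$ is the ideal $\fP/\fp\CO_N$, so $\fp$ divides $\alpha\fP$ and $\fp^2$ divides $\Nm(\alpha)$. This is impossible as $\alpha$ is prime.

The pair determines $F\alpha$, and hence determines $\alpha$ up to one of $O((\log A)^{n-1})$ units. So we obtain $\gg Y^{6n}(\log Y)^{-7n}$ admissible pairs. Step 1 with $e>7n$ finishes the proof.
\end{proof}

\subsection{The descent}
\begin{proof}[Proof of Theorem \ref{surface}]
We may assume that $f$ and $g$ are irreducible. The curve $f=dz^3$ has Jacobian $E_k$ with $k=16D_fd^2$. It is induced by the $E_k[\lambda]$-torsor formed by the roots of $f$. This torsor gives a nonzero class $[f]\in H^1(K,\eta)$, and neither $\eta$ nor $\pm[f]$ depends on $d$. Similarly $g$ gives a nonzero class $[g]\in H^1(K,\chi_{D_g})$. By hypothesis $\eta\ne1$ and $\eta\neq\chi_{D_g}|_{G_K}$.

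Let $S$ be large, containing the places where $6D_f$ is not a unit or $f$ is not integral. Consider the Selmer structure given by $\CL_v(16D_fd_v^2)$ for $v\in S$ and unramified elsewhere. Its Selmer group contains $[f]$. Suppose that it contains an eigenvector $s\in H^1(F,\chi_s)$ of $c$ independent of $[f]$.

Work in a finite Galois extension of $F$ containing $K_1=K(\sqrt{D_f},\sqrt{D_g})$ and splitting $s$, $[f]$ and $[g]$. Choose $\tau_0$ of $2$-power order, nontrivial on $K$, with $\chi_s(\tau_0)=1$. The three classes restrict to linearly independent homomorphisms on $G_{K_1}$. So there is $\tau_1\in G_{K_1}$ killed by $[f]$ and $[g]$ but not by $s$.

Let $\fq\notin S$ be a prime with Frobenius element $\tau_1\tau_0$. It is inert in $K$ and $\mathrm{loc}_\fq(s)\neq0$. Both $f$ and $g$ have roots in $F_\fq$, since $\tau_0$ fixes a root of each. Add $\fq$ to $S$, with $d_\fq$ a value of $g$ of valuation $1$ modulo $3$. By Lemmas \ref{local}(i) and \ref{cut}, the dimension of the Selmer group drops by one, and $[f]$ remains in it. After finitely many steps it is spanned by $[f]$.

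Apply Proposition \ref{values} with $F'=K(\sqrt{D_f})$ and with $\sigma$ the generator of $\Gal(F'/K)$. We get a value $d$ of $g$ whose prime factors outside $S$ are silent. So $k=16D_fd^2$ is suitable everywhere, and $\Sel_\lambda(E_k/K)$ is spanned by $[f]$. By Theorem \ref{converse} the group $E_k(K)$ is infinite, so $[f]$ is the Kummer class of a point. Thus the plane cubic $f=dz^3$ has a point over $K$, and hence over $F$. At this point $z\neq0$, so $d$ is a value of $f$ as well as of $g$.
\end{proof}

\section{Cubic forms in eight variables}
In this section we prove Theorem \ref{main}. Let $\Gr$ be the $12$-dimensional Grassmannian of lines in $\BP^7$. For $L\in\Gr$ let $D(L)$ be the discriminant of $C|_L$, and let $Z_L\subset\BP(L^\perp)$ be the base locus of the pencil $(q_x)_{x\in L}$. We say that $Z_L$ is \emph{smooth} if it is a smooth surface in $\BP^4$. Note that $L\cap L^\perp=0$ unless $C|_L$ is a multiple of a cube.

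\subsection{General forms}
Call $L$ a \emph{flex line} if $C|_L$ is a nonzero multiple of a cube. If $x_2$ is its triple root, the pencil descends to $L^\perp/x_2$. Call a flex line \emph{regular} if $\dim L^\perp=5$ and the determinant of this pencil has four distinct roots.

Call $L$ \emph{exceptional} if one of the following holds over the algebraic closure.
\begin{itemize}
\item $C|_L$ is a multiple of a cube, possibly zero.
\item $Z_L$ contains a line of $X$.
\item $D(L)=0$, and either $Z_L$ is not smooth or it contains a line $L'$ with $D(L')=0$.
\end{itemize}

\begin{lemma}\label{generic}
There is a nonzero polynomial $\Delta$ such that, if $\Delta(C)\ne0$, then $X$ is smooth and:
\begin{enumerate}[(i)]
\item the lines $L\subset X$ with $\dim L^\perp>5$ or $\delta_L=0$ form a set of dimension at most $5$;
\item the flex lines which are not regular form a set of dimension at most $9$;
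\item the exceptional lines form a set of dimension at most $10$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $L$. By homogeneity it suffices to show that the three conditions have codimension at least $7$, $3$ and $2$ in the space of forms. Once the coefficients $\langle L,L,\cdot\rangle$ are fixed, both the pencil and the cubic form on a complement of $L\cap L^\perp$ in $L^\perp$ are arbitrary.

(i) The condition $L\subset X$ has codimension $4$. Then $\dim L^\perp>5$ means that a $3\times6$ matrix drops rank, which has codimension $4$. The pairs of singular conics form an irreducible set of codimension $2$, and not all such pairs span a pencil with $\delta_L=0$. So $\delta_L=0$ has codimension at least $3$.

(ii) Being a flex line is an irreducible condition of codimension $2$, and for the general such form $L$ is regular.

(iii) The first condition has codimension $2$. If it fails, a line $L'\subset Z_L\cap X$ is disjoint from $L$. It imposes $16$ independent linear conditions and depends on $12$ parameters. Finally $D(L)=0$ is an irreducible condition of codimension $1$. For the general such form $Z_L$ is smooth and $D(L')\neq0$ for its sixteen lines.
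\end{proof}

From now on $C$ satisfies the hypotheses of Theorem \ref{main}.

\subsection{Local constructions}
\begin{lemma}\label{real}
$X$ contains a line split over $\BR$.
\end{lemma}
\begin{proof}
The manifold of oriented planes in $\BR^8$ is a complex quadric of dimension $6$. The Euler class $e$ of its tautological bundle $\mathcal V$ is the hyperplane class up to sign, so $e^6\neq0$ in rational cohomology. The form $C$ is a section of $\mathrm{Sym}^3\mathcal V^*$, which has Euler class $3e^2$. As $X$ is smooth, this section is transverse to zero. Its zero set is therefore a closed $8$-manifold on which $e^4\neq0$, and so $e\neq0$ on it.

Remove from this manifold the lines in Lemma \ref{generic}(i). They have codimension at least $3$, so $e$ is still nonzero on the complement. There the Euclidean metric makes $\delta_L$ a nowhere vanishing section of $\mathrm{Sym}^3\mathcal V^*$. Its Laplacian is a section of $\mathcal V^*$, and so vanishes at some $L$. Then $\delta_L$ is a nonzero harmonic binary cubic, and has three distinct real roots.
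\end{proof}

We next compute $Z_L$ near a degenerate line. Let $L_0=\langle x_1,x_2\rangle$ be defined over a completion $\BQ_v$, with $\dim L_0^\perp=5$. Suppose that either $L_0\subset X$, in which case put $J=\{1,2\}$, or $L_0$ is a flex line with triple root $x_2$, in which case put $J=\{2\}$.

For $j\in J$ choose $c_j\in\BQ_v^\times$ and a vector $e_j$ with $\langle x,x,e_j\rangle=s_j^2$ for $x=s_1x_1+s_2x_2$. Let $\varepsilon=r^2$ with $r\in\BQ_v^\times$ small. Let $L_\varepsilon$ be obtained by replacing $x_j$ by $x_j+\varepsilon c_je_j$ for $j\in J$. Then
\begin{equation}\label{f}
C|_{L_\varepsilon}=C|_{L_0}+3\varepsilon\sum_{j\in J}c_js_j^3+O(\varepsilon^2).
\end{equation}
Let $W$ be a complement in $L_0^\perp$ to the span of the $x_j$, $j\in J$.

\begin{lemma}\label{limit}
In suitable coordinates $(w_j,z)\in\BQ_v^J\oplus W$, the surface $Z_{L_\varepsilon}$ tends as $r\to0$ to the base locus $Z_*$ of the pencil
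\begin{equation}\label{pencil}
q_x(z)-3\sum_{j\in J}c_js_jw_j^2\qquad(x=s_1x_1+s_2x_2).
\end{equation}
Moreover $C/\varepsilon$ tends to a cubic form which equals $3\sum_{j\in J}c_jw_j^3$ on $Z_*$.
\end{lemma}
\begin{proof}
Solving the three linear equations to first order, we find that $L_\varepsilon^\perp$ is spanned by vectors $y_j=x_j-2\varepsilon c_je_j+O(\varepsilon^2)$ and $z+O(\varepsilon)$, $z\in W$. Use the coordinates
\[y=\sum_{j\in J}w_jy_j+r\,(z+O(\varepsilon)).\]
Since $\langle L_0,L_0,L_0^\perp\rangle=0$, the pencil of $L_\varepsilon$ evaluated at $y$ is
\[\varepsilon q_x(z)+(1-4)\varepsilon\sum_{j\in J}c_js_jw_j^2+O(r^3).\]
Similarly $C(y)=-6\varepsilon\sum c_jw_j^3+3\varepsilon\sum w_jq_{x_j}(z)+O(r^3)$. On $Z_*$ we have $q_{x_j}(z)=3c_jw_j^2$.
\end{proof}

If $Z_*$ is smooth, the lines of $Z_{L_\varepsilon}$ converge to those of $Z_*$, and for small $r$ they have the same fields of definition.

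\begin{proposition}\label{open}
For each place $v$ of $\BQ$ there is a nonempty open set $\Omega_v\subset\Gr(\BQ_v)$ such that, for $L\in\Omega_v$, the surface $Z_L$ is smooth and the following hold.
\begin{enumerate}[(i)]
\item If $v\in\{3,\infty\}$, then $D(L)\in-3\BQ_v^{\times2}$, all sixteen lines $L'\subset Z_L$ are defined over $\BQ_v$, and $C|_L$ and each $C|_{L'}$ have a simple root over $\BQ_v$.
\item If $v\notin\{3,\infty\}$, then on each line $L'\subset Z_L$, over its field of definition, $C$ takes a nonzero value $d$ which is also a value of $C|_L$ and for which $E_{16D(L)d^2}$ has good reduction.
\end{enumerate}
\end{proposition}
\begin{proof}
The conditions are open, so it is enough to find one such $L$.

(i) Let $L_0\subset X$ be a split line. It exists by hypothesis if $v=3$ and by Lemma \ref{real} if $v=\infty$. In an affine coordinate $t$ on $L_0$, the pencil on $W$ is $\sum_{i=1}^3a_i(t-t_i)z_i^2$ with distinct $t_i\in\BQ_v$. The basis $x_1,x_2$ is at our disposal. So \eqref{pencil} is $\sum_{i=1}^5a_i(t-t_i)z_i^2$, where $t_4,t_5$ are arbitrary and $(z_4,z_5)=(w_1,w_2)$. The square classes of $a_4,a_5$ are also arbitrary, even when $c_1,c_2$ are required to be cubes.

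Put $b_i=a_i\prod_{j\neq i}(t_i-t_j)$. Taking $t_4$ close to $t_1$ and $t_5$ close to $t_2$, we can give $b_1$ and $b_2$ the square class of $b_3$. We then do the same for $b_4,b_5$ by the choice of the cubes $c_1,c_2$. The lines of the smooth surface $Z_*$ are
\[z_i=\pm\sqrt{b_3/b_i}\,(\alpha+\beta t_i),\qquad(\alpha:\beta)\in\BP^1 .\]
They are defined over $\BQ_v$, and $(w_1,w_2)$ are coordinates on each. By \eqref{f} and Lemma \ref{limit}, all seventeen binary forms, divided by $3\varepsilon$, tend to forms equivalent to $s_1^3+s_2^3$. So $L_\varepsilon$ has the required properties.

(ii) On a dense open subset of $X(\BQ_v)\neq\emptyset$ the second fundamental form is a nondegenerate quadratic form in six variables, and so is isotropic. Its isotropic directions give flex lines or lines of $X$. The pairs consisting of a point and such a direction form a $10$-dimensional manifold over $\BQ_v$. The lines of $X$ account for at most $9$ dimensions. By Lemma \ref{generic}(ii) there is therefore a regular flex line $L_0$ over $\BQ_v$.

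Choose $x_1\in L_0$ which is not a root of the quartic determinant, so that $Z_*$ is smooth. Put $a=C(x_1)$ and $c_2=1$, and let $\varepsilon\to0$ through squares with $3\varepsilon\in a\,\BQ_v^{\times3}$. The section $w_2=0$ of $Z_*$ is a smooth curve of genus one, so every line of $Z_*$ has a point with $w_2=1$ over its field of definition. By Lemma \ref{limit} and \eqref{f}, the number $d=3\varepsilon$ is a value of $C$ on each $L'$ and on $L_\varepsilon$. Also $D(L_\varepsilon)=-27a^2d^2(1+o(1))$. Hence $16D(L_\varepsilon)d^2\in-432\,\BQ_v^{\times6}$. The corresponding curve is the Fermat cubic, which has good reduction.
\end{proof}

\subsection{Choice of a rational line}
For a rational line $L$ we compute $D(L)$ in a basis of $L\cap\BZ^8$, after scaling $C$ to have integer coefficients.

\begin{proposition}\label{global}
There are a finite set of places $S\supset\{\infty,2,3\}$ and a line $L\in\Gr(\BQ)$ such that
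\begin{itemize}
\item $L\in\Omega_v$ for $v\in S$;
\item for $p\notin S$, the reduction of $L$ is not exceptional and $p^2\nmid D(L)$;
\item some $p\notin S$ divides $D(L)$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $\CE$ be the closure of the set of exceptional lines. For $x\in\BP^7$ let $\CE_x\subset\BP^6$ be the set of lines in $\CE$ through $x$. By Lemma \ref{generic}(iii), $\CE_x$ has codimension at least two for general $x$, and $\mathcal Z=\{x:\CE_x=\BP^6\}$ has codimension at least two in $\BP^7$. By Bertini's theorem, $D$ does not vanish on all lines through any point.

By constructibility we can choose $S$ such that the following hold for $p\notin S$. The exceptional lines modulo $p$ lie in the reduction of $\CE$. There are $\BF_p$-points outside $\mathcal Z$. Through each of them there is an $\BF_p$-line outside $\CE'=\CE\cup\{D=0\}$.

By Ekedahl's sieve \cite{Ek} there is a general point $x\in\BP^7(\BQ)$, not on $X$, which lies on a line of $\Omega_v$ for each $v\in S$ and avoids $\mathcal Z$ modulo every $p\notin S$. In the space of lines through $x$, the sextic hypersurface $D=0$ is smooth outside $\CE_x$, because $X$ is smooth and $x\notin X$. So it is reduced.

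Choose a rational line $L_0\notin\CE'$ through $x$ which lies in every $\Omega_v$, $v\in S$. It reduces into $\CE'$ at only finitely many primes $p\notin S$. Choose a rational line $L_1$ through $x$ which avoids $\CE'$ modulo each of these primes. We take $L_1$ general, so that the pencil spanned by $L_0$ and $L_1$ misses $\CE$, and $D$ restricts on it to a binary sextic without repeated factors. The pencil meets $\CE$ modulo only finitely many primes. Modulo each $p\notin S$, one of $L_0,L_1$ lies outside $\CE'$.

We now use Greaves's squarefree sieve for binary forms of degree at most six (\cite{Gr}; see \cite[Section 5]{VA} for the version with prescribed behaviour at finitely many primes). It gives a set of members of the pencil, of positive density, with the first two properties and with the $S$-part of $D(L)$ fixed. On this set $|D(L)|$ is unbounded, which gives the third property.
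\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $L$ as in Proposition \ref{global} and put $f=C|_L$. We first find a line $L'\subset Z_L$ over a tower of extensions of $\BQ$ of degrees $2$, $4$ and $5$. The discriminant of the pencil is a quintic, so it has a root of degree $1$, $2$, $4$ or $5$. This root gives a quadric of rank $4$ containing $Z_L$. After quadratic extensions, one of its rulings defines a conic bundle $Z_L\to\BP^1$ with four singular fibres. One of these fibres is defined over an extension of degree $1$, $2$ or $4$, and its components are defined over a further quadratic extension.

Let $F$ be the field of definition of $L'$. By Proposition \ref{open}(i) it is totally real and $3$ splits completely in it. If its degree is odd, replace it by its compositum with a real quadratic field which is split at $3$ and unramified at the primes dividing $D_f$. Then $F$ has even degree and is still contained in a tower as above. Put $g=C|_{L'}$. We check the hypotheses of Theorem \ref{surface}.

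We have $D_f<0$. At $v\mid3$ both forms have simple roots, so they take values in every class modulo cubes. Since $D_f\in-3\BQ_3^{\times2}$, one of these classes makes $16D_fd_v^2$ suitable. The other places above $S$ are covered by Proposition \ref{open}(ii).

Let $v$ lie above $p\notin S$, and compute $g$ in a basis of $L'\cap\CO_{F_v}^8$. As the reduction of $L$ is not exceptional, $g$ is nonzero modulo $v$. So it takes a unit value $d_v$.
\begin{itemize}
\item If $p\nmid D_f$, the curve $f=d_vz^3$ has good reduction, and so has an $F_v$-point.
\item If $p\mid D_f$, then $f$ has a simple root modulo $p$, so the curve again has an $F_v$-point. Moreover $Z_L$ is smooth modulo $p$, so $F$ is unramified at $p$ and $v(D_f)=1$. Thus $16D_fd_v^2$ is not a square, and is suitable. Also $v(D_g)=0$.
\end{itemize}
The second case occurs for some $p$. Hence $D_g\neq0$ and $\sqrt{D_f}\notin K(\sqrt{D_g})$.

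By Theorem \ref{surface} and \eqref{orth}, and since $L\cap L'=0$, we have $X(F)\neq\emptyset$. Applying Lemma \ref{down} at each step of the tower gives $X(\BQ)\neq\emptyset$.
\end{proof}

\appendix
\section{Points of degree two, four and five}
In this appendix $F$ is any field of characteristic zero. We use the following theorem: a cubic surface over $F$ with a closed point of degree prime to $3$ has an $F$-point. It is due to Alexeev--Schreieder \cite{AS}, building on work of Coray and Voisin; the singular case is in \cite{Co}. The configuration of ten points used below is classical; see \cite{EP}.

\begin{lemma}\label{down}
If a cubic hypersurface of dimension at least two over $F$ has a point over an extension of degree $2$, $4$ or $5$, then it has an $F$-point.
\end{lemma}
\begin{proof}
If the conjugates of the point lie in a $\BP^3$, apply the theorem just quoted. So we may assume that the cubic is a threefold in $\BP(V)=\BP^4$, containing a Galois orbit $P$ of five independent points $p_i$. Over $\bar F$ take these as coordinate points. An element $\phi\in\bigwedge^2V$ is then a skew matrix. If its rows are nonzero, let $Z(\phi)$ be the union of the tangent vectors at the $p_i$ pointing towards the rows. This construction commutes with the Galois action.

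We claim that for general $\phi$ there is a unique elliptic normal quintic $E\supset Z(\phi)$ on which $2P\sim2H$, where $H$ is the hyperplane class. The elliptic quintics through $P$ with $2P\sim2H$ form a family of dimension $9$: there are $5$ moduli for $(E,P)$, and $4$ for the diagonal torus. On such a curve $2P$ is cut out by a quadric $Q_0$, so it imposes exactly nine conditions on quadrics. The one relation is the residue theorem for $(Q/Q_0)\,dz$, and it involves the derivative at every $p_i$. Applied to $Q=x_ix_j$, it shows that $2P=Z(\phi)$ for some $\phi$, which is unique up to a scalar.

Moreover $Z(\phi)$ determines $E$. The quadrics containing it are spanned by $Q_0$ and the five Pfaffians defining $E$. Their linear syzygies do not involve $Q_0$, and by the Pfaffian resolution they involve the whole span of the Pfaffians. So the map $E\mapsto[\phi]\in\BP^9$ is injective, and hence dominant. This proves the claim.

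Let $\mathcal A$ be the vector space of cubic forms vanishing on $P$. Containing $Z(\phi)$ is expressed by five bilinear equations on $\mathcal A\times\bigwedge^2V$. Their zero set is a vector bundle over the locus of $\phi$ with nonzero rows. The rest of it has codimension greater than five, so the zero set is irreducible. Hence the generic cubic over the function field $F(\mathcal A)$ contains $Z(\phi)$ for some general $\phi$ defined over that field.

The curve $E$ is defined over the same field, by uniqueness. Either the generic cubic contains $E$, or it cuts out $2P$ together with an effective divisor equivalent to $3H-2P\sim H$. In both cases it contains a rational hyperplane section of $E$. So one of its hyperplane sections is a cubic surface with a zero-cycle of degree $5$, and has a point over $F(\mathcal A)$. This point specializes to an $F$-point on the given cubic, by the valuative criterion of properness.
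\end{proof}

\end{document}
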